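\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ingr}[thm]{Ingredient}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{remark*}{Remark}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\RP{\mathbb{RP}}
\def\cB{\mathcal B}
\def\bH{\mathbf H}
\def\cone{\operatorname{cone}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\wt{\widetilde}
\def\ol{\overline}

\begin{document}

\title[Fixed sets of involutions]{A converse to Smith's theorem\\ for involutions of spheres\\ and a problem of Quinn}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of P.~A.~Smith, the fixed set of an involution of a sphere is a mod 2 cohomology manifold with the mod 2 cohomology of a sphere. Converses are known for polyhedra. Quinn asked for a stable converse in which the space need not even be a neighborhood retract. We prove that
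\begin{enumerate}
\item every finite dimensional compactum satisfying Smith's conditions is the fixed set of an involution of $S^n$, for all large $n$, and
\item every properly embedded, mod 2 acyclic, mod 2 homology manifold in $\R^n$ is the fixed set of an involution of $\R^{n+k}$, for all large $k$.
\end{enumerate}
The second statement solves Quinn's problem at the prime 2. We also determine which pairs of integers occur as the mod 2 dimension and the covering dimension of such a fixed set.
\end{abstract}

\maketitle

\section{Introduction}

The fixed set of a periodic homeomorphism of a sphere can be very wild. It need not be a manifold, or even an absolute neighborhood retract (ANR). Its cohomology, however, is tightly constrained. Smith \cite{Sm} showed in 1938--39 that when the period is a prime $p$, the fixed set has the mod $p$ cohomology of a sphere, globally and locally (see \cite{Bo} and \cite[V.20]{Br}).

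The converse problem asks which spaces with these properties are fixed sets. For polyhedra it was studied by Jones \cite{J1}, \cite{J2} and by Cappell and Weinberger \cite{CW}; see also the survey \cite{We}. These methods work on the boundary of a regular neighborhood of the proposed fixed set, and a general compactum has no such neighborhood. Quinn \cite[\S4]{Q2} singled out the non-ANR case as the one likely to have the strongest applications, and posed the following test case \cite[Problem 4.2]{Q2}:

\begin{quote}
``Suppose $X\subset R^n$ is an even-codimension properly embedded possibly non-ENR $\Z/p\Z$ homology manifold and is $\Z/p\Z$ acyclic. Is there a $\Z/p\Z$ action on $R^{n+2k}$ for some $k$ with fixed set $X\times\{0\}$?''
\end{quote}

We answer this for $p=2$, by characterizing the fixed sets of involutions of spheres. Throughout, a compactum is a compact metrizable space, cohomology is \v Cech cohomology, and $\dim$ is covering dimension.

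\begin{definition}\label{def}
A \emph{Smith $r$-sphere} is a finite dimensional compactum $X$ which is a $\Z/2$-cohomology $r$-manifold with $H^*(X;\Z/2)\cong H^*(S^r;\Z/2)$.
\end{definition}

For $r\ge1$, and given the global condition, the local condition says the following. For each $x\in X$, as $O$ runs over the open neighborhoods of $x$, the inverse system $\{H^*_c(O;\Z/2)\}$ maps pro-isomorphically to $\wt H^*(X;\Z/2)$. The empty set is the case $r=-1$.

\begin{thm}[Realization Theorem]\label{main}
A space is homeomorphic to the fixed set of an involution of a sphere if and only if it is a Smith sphere. More precisely, a Smith sphere which embeds in $\R^e$ is the fixed set of an involution of $S^n$ for every $n\ge 2e+13$.
\end{thm}

No assumption is made on local fundamental groups, or on cohomology with any other coefficients. The Euclidean version is a consequence:

\begin{thm}\label{quinn}
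Let $X\subset\R^n$ be a closed subset which is a $\Z/2$-acyclic $\Z/2$-homology manifold. For every $k\ge 2n+15$ there is an involution of $\R^{n+k}$ with fixed set $X\times\{0\}$.
\end{thm}

Dranishnikov \cite{D2} constructed rational homology 5-manifolds of large covering dimension, and Quinn suggested that it might be appropriate to leave such spaces out of the theory. The next result shows that their mod 2 analogues do occur as fixed sets.

\begin{cor}\label{dimension}
There is an involution of a sphere whose fixed set is a Smith $r$-sphere of covering dimension $d$ if and only if $d=r$ or $3\le r\le d$. In particular, the fixed set of an orientation preserving involution can have odd codimension in the sense of covering dimension.
\end{cor}

To prove Theorem \ref{main}, we construct the free part of the action by surgery with control in $X$, compactify it by $X$, and recognize the result as a sphere. Hambleton and Pedersen \cite{HP} used bounded surgery in this way for actions whose singular set is a standard sphere. For other uses of Edwards's recognition theorem to produce wild actions, see \cite[\S3]{CLW}. Two further points are needed for a general $X$. First, no Poincar\'e complex is given in advance. We extract one from a bordism class, beginning with surgery below the middle dimension in the manner of Kreck \cite{Kr}. Smith's conditions are what make the remaining homology projective. Second, we let the involution reverse orientation. The relevant bordism groups and Wall groups are then finite 2-groups, so they see only the mod 2 cohomology of $X$. A single Arf invariant remains, and it can be changed.

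In \S2 we set up the control and state the results that we quote. The main ones are the controlled surgery of Ferry and Pedersen \cite{FP}, the calculations of Carlsson and Pedersen \cite{CP}, and the recognition theorems of Edwards and Quinn. Theorem \ref{main} is proved in \S3, Theorem \ref{quinn} in \S4, and Corollary \ref{dimension} in \S5.

\begin{remark*}
Reversal of orientation is essential to the proof, although suspension then gives involutions of both kinds. We make no claim about odd primes. We have not tried to optimize the bounds on the ambient dimension.
\end{remark*}

\section{Some ingredients for the proof of Theorem \ref{main}}

Necessity in Theorem \ref{main} is Smith's theorem. A Smith $r$-sphere with $r\le2$ is a genuine sphere \cite[V.16.32]{Br}. So we fix a Smith $r$-sphere $X\subset\R^e$ with $r\ge3$. Let $G=\Z/2$, with generator $g$. Let $R=\Z[G]$, with the involution $\bar g=-g$.

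Choose compact connected polyhedral neighborhoods $X_0\supset X_1\supset\cdots$ of $X$ with intersection $X$, where $X_0$ is a cube. Put
\[
T=\bigcup_{i\ge0}X_i\times[2^{-i-1},2^{-i}],\qquad \ol T=T\cup (X\times\{0\})\subset\R^{e+1},
\]
and let $a=e+1=\dim T$. We identify $X$ with $X\times\{0\}$. The deformation $(y,t)\mapsto(y,\max(t,s))$ shows that $T$ and $\ol T$ are contractible.

Let $U\subset X_i$ be an open ball about $x\in X$. The same deformation shows that the neighborhood $O=\ol T\cap(U\times[0,2^{-i}))$ has two properties:
\begin{enumerate}
\item[(T1)] $O\cap T$ is contractible;
\item[(T2)] $H^*_c(O')\to H^*_c(O)$ is zero, where $O'=\ol T\cap(U\times[0,2^{-i-1}))$.
\end{enumerate}
For (T2), note that the map of pairs $(\ol T,\ol T\setminus O)\to(\ol T,\ol T\setminus O')$ deforms into $\ol T\setminus O'$.

A countable family of compact subsets of $T$ is \emph{null} if, for each $\varepsilon>0$, all but finitely many members have diameter less than $\varepsilon$ and lie within $\varepsilon$ of $X$. Given $\pi:K\to T$, a family of cells, chains or singular spheres in $K$ is null if its image in $T$ is. A \emph{controlled complex} is a finite dimensional CW complex $K$ with a map $\pi:K\to T$ for which the closed cells form a null family. A map $f:K\to K'$ is \emph{controlled} if the sets $\pi(\sigma)\cup\pi'f(\sigma)$, for $\sigma$ a closed cell, form a null family. Controlled homotopies are defined in the same way. A polyhedron mapping properly to $T$ is a controlled complex once it is finely triangulated. We use controlled cellular approximation without comment.

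We call $K$ \emph{$j$-connected over $X$} if it is $j$-connected and the following holds. Every neighborhood $O\subset\ol T$ of a point of $X$ contains a neighborhood $O'$ such that, for $-1\le i\le j$, each map $S^i\to\pi^{-1}(O')$ extends to $D^{i+1}\to\pi^{-1}(O)$. Since $X$ is compact, every null family of $i$-spheres, $0\le i\le j$, then bounds a null family of discs. By (T1), $T$ is $j$-connected over $X$ for all $j$.

The corresponding algebra is the continuously controlled category $\cB(\Lambda)=\cB(\ol T,X;\Lambda)$ of \cite{CP}, for a ring $\Lambda$. An object is a based free $\Lambda$-module whose basis elements sit at a null family of points of $T$. A morphism is a linear map $f$ such that the sets $\{b\}\cup\operatorname{supp}f(b)$, for $b$ in the basis, form a null family. Transposition of matrices is a duality. The cellular chain complex $C(K)$ of a controlled complex lies in $\cB(\Z)$. It lies in $\cB(R)$ if $K$ is a free $G$-complex and $\pi$ is invariant. Its dual is the complex of finitely supported cochains.

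To take homology, we embed $\cB(\Lambda)$ in the abelian category of \emph{$\cB(\Lambda)$-modules}, that is, contravariant additive functors to abelian groups. The objects of $\cB(\Lambda)$ are called \emph{free}, and their summands are the finitely generated projective modules. A $\cB(R)$-module is the same as a $\cB(\Z)$-module with a $G$-action. We write $\bH_j$ for homology taken in these categories.

We say that a complex \emph{lives in} a set of degrees if it is chain equivalent to a bounded complex of finitely generated projectives concentrated there. A bounded complex of finitely generated projectives which is exact below degree $j$ lives in degrees $\ge j$. If it also lives in degrees $\le j$, then its only homology is $\bH_j$, which is finitely generated projective.

\begin{ingr}\label{kill}
Let $K$ be $(j-1)$-connected over $X$, where $j\ge0$.
\begin{enumerate}
\item There is a null family of maps $S^j\to K$ such that attaching cells along any null family containing it makes $K$ $j$-connected over $X$.
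\item If $j>a$, then $\pi$ has a controlled homotopy section $s:T\to K$, and $\bH_i(K)\cong\bH_i(T)$ for $i<j$.
\item If $j>a$, every null family of cellular $j$-cycles is represented by a null family of maps $S^j\to K^{(j)}$.
\end{enumerate}
\end{ingr}

\begin{proof}
By induction over skeleta there are a controlled map $s:T^{(j)}\to K$ and a controlled cellular homotopy $h$ from the inclusion of $K^{(j-1)}$ to $s\pi$. Each $j$-cell $\sigma$ of $K$ gives a sphere $\delta(\sigma)$, made of $\sigma$, $s\pi(\sigma)$ and $h(\partial\sigma)$. Each $(j+1)$-cell $\tau$ of $T$ gives a sphere $s(\partial\tau)$.

Attach cells along these spheres. Then $s$ extends to $T^{(j+1)}$ and $h$ extends to $K^{(j)}$. So any $j$-sphere is homotopic, with control, to the image under $s$ of a sphere in $T$, and that sphere can be contracted in $T^{(j+1)}$. This proves (1).

If $j>a$, then $s$ is defined on $T$, and $\pi s$ is controlled homotopic to the identity by (T1). Together with $h$, this gives (2). Also $\pi$ vanishes on $j$-chains, so a cycle $\sum n_\sigma\sigma$ equals $\sum n_\sigma\delta(\sigma)$. Joining these spheres by small paths gives (3).
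\end{proof}

The next statement is the only place where Smith's local condition is used. Since $\ol T$ is contractible, $H^*_c(T;\Z/2)=\wt H^{*-1}(X;\Z/2)$. So the locally finite homology $H_*^{lf}(T;\Z/2)$ has just one nonzero class $[T]$, of degree $r+1$.

\begin{ingr}\label{duality}
Cap product with $[T]$ is a chain equivalence
\[
C(T;\Z/2)^{r+1-*}\longrightarrow C(T;\Z/2)
\]
in $\cB(\Z/2)$.
\end{ingr}

\begin{proof}
Coefficients are $\Z/2$. The map is an isomorphism on ordinary homology. Let $O$ run over the neighborhoods in $\ol T$ of a point of $X$. By (T2), $\{H^*_c(O\cap T)\}$ is pro-isomorphic to $\{H_c^{*-1}(O\cap X)\}$. By Definition \ref{def}, it therefore maps pro-isomorphically to $H^*_c(T)$. By (T1), $\{H_*(O\cap T)\}$ maps pro-isomorphically to $H_*(T)$. Thus cap product is a pro-isomorphism at each point of $X$.

It follows that the mapping cone is acyclic and that, by compactness of $X$, each null family of cycles in it bounds a null family of chains. Now define a contraction $\gamma$ by induction on degree, choosing $\gamma(b)$ to bound the cycle $b-\gamma\partial b$.
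\end{proof}

There need not be a mod 2 equivalence from $X$ to $S^r$, so we compare both with the Moore space $Y=S^r\cup_2e^{r+1}$. Its homotopy groups are finite 2-groups, and $H^j(X;\Pi)=0$ for $j>r$ and every finite abelian 2-group $\Pi$. Hence the generator of $H^r(X;\Z/2)$ lifts through the Postnikov tower to a map $\rho:X\to Y$. Extend $\rho$ over some $X_{i_0}$.

\begin{ingr}\label{theories}
Let $h$ be a homology theory whose coefficient groups $h_j$ are finite 2-groups. Then $\varprojlim\wt h_n(X_i)$ has the same order as $h_{n-r}$. Its image under $\rho$ in $\wt h_n(Y)$ equals the image of $\wt h_n(S^r)$.
\end{ingr}

\begin{proof}
Inverse limits of finite groups are exact. By induction on the order of a finite abelian 2-group $\Pi$, the group $\varprojlim\wt H_j(X_i;\Pi)$ vanishes for $j\ne r$. For $j=r$ it is an exact functor of $\Pi$, has order $|\Pi|$, and maps onto $H_r(Y;\Pi)=\Pi/2$.

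The $X_i$ have bounded dimension. The limit of their Atiyah--Hirzebruch spectral sequences therefore converges to $\varprojlim\wt h_*(X_i)$, and it is concentrated in column $r$. Compare it with the spectral sequence of $Y$, in which filtration $r$ is the image of $\wt h_*(S^r)$.
\end{proof}

The remaining ingredients are quoted. The first concerns compact surgery.

\begin{ingr}\label{wall}
The groups $Wh(G)$, $\wt K_0(R)$ and $K_j(R)$, $j<0$, vanish \cite{Ba}. The group $L_j(R)$ is $\Z/2$ for $j$ even and $0$ for $j$ odd, and $L_2(\Z)\to L_2(R)$ is an isomorphism \cite[13A.1]{Wa}. If $6\le j\le\ell$ and $j\equiv2\pmod4$, there is $\kappa\in[\RP^\ell,G/PL]$ whose restriction to $\RP^j$ has nonzero surgery obstruction in $L_j(R)$.
\end{ingr}

Here $G/PL$ is the usual classifying space for normal maps. For the last assertion, take the connected sum of $\RP^j$ with the Kervaire problem. Its normal invariant extends over $\RP^\ell$ by \cite[\S14D]{Wa}.

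\begin{ingr}[Carlsson--Pedersen \cite{CP}]\label{steenrod}
Let $Z$ be a nowhere dense closed subset of a compactum $\ol Z$. For $Z$ finite dimensional, there are natural isomorphisms with reduced Steenrod homology
\begin{align*}
K_n(\cB(\ol Z,Z;R))&\cong\wt H_{n-1}(Z;\mathbf K^{-\infty}(R)),\\
L^{-\infty}_n(\cB(\ol Z,Z;R))&\cong\wt H_{n-1}(Z;\mathbf L^{-\infty}(R)).
\end{align*}
Here $K_0$ is that of the idempotent completion. For $(\ol Z,Z)=(D^{r+1},S^r)$, the resulting isomorphism from $L^{-\infty}_{n-r-1}(R)$ is given by crossing with $\R^{r+1}$ (see also \cite{R2}).
\end{ingr}

Apply this to $(\ol T,X)$, using Milnor's $\varprojlim^1$ sequence. The $X_i$ are connected and $\mathbf K^{-\infty}(R)$ is connective, so $K_n(\cB(R))=0$ for $n\le0$. This has two consequences. First,
\begin{equation}\label{K}
\text{finitely generated projective $\cB(R)$-modules are stably free.}
\end{equation}
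Second, the Rothenberg sequences show that $L_n(\cB(R))=L_n^{-\infty}(\cB(R))$, where the undecorated group is $L^h$. So Ingredients \ref{theories} and \ref{wall} give
\begin{equation}\label{L}
L_n(\cB(R))\cong\Z/2\quad\text{when $n-r$ is odd.}
\end{equation}

\begin{ingr}[Ferry--Pedersen \cite{FP}; see also \cite{Pe}]\label{surgery}
Let $E$ be a controlled complex with a double cover $\wt E$ which is 1-connected over $X$. Suppose that cap product with a locally finite class, twisted by this cover, is an equivalence $C(\wt E)^{N-*}\to C(\wt E)$ in $\cB(R)$, where $N\ge6$. A proper degree one normal map to $E$ from a PL $N$-manifold without boundary has an obstruction in $L_N(\cB(R))$. If it vanishes, then $E$ is controlled homotopy equivalent to a PL $N$-manifold without boundary.
\end{ingr}

The theorem in \cite{FP} is phrased with bounded control, and implies this form as follows. The surgery problem and an algebraic null-cobordism of its obstruction involve finitely many null families. For each null family, there is a larger one over whose members the 0-spheres and loops of $\wt E$ lying over members of the first can be filled. Iterating gives a countably generated, hence metrizable, coarse structure on $T$ \cite[Ch.~2]{Ro}. In that metric all the data are bounded, $E$ has bounded fundamental group $G$, and bounded maps are controlled.

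\begin{ingr}\label{recognition}
Let $\Sigma$ be a finite dimensional compactum which is an integral cohomology $N$-manifold with the cohomology of $S^N$, where $N\ge5$. Suppose $\Sigma$ has a dense open subset which is a simply connected PL manifold and is uniformly locally 0- and 1-connected. Then $\Sigma$ is homeomorphic to $S^N$.
\end{ingr}

\begin{proof}
By \cite{EW}, $\Sigma$ is locally 0- and 1-connected, and maps of 2-complexes to $\Sigma$ can be approximated by maps into the open subset. Thus $\Sigma$ is simply connected and, by general position, has the disjoint discs property. A cohomology manifold is cohomologically locally connected \cite[Ch.~I]{Bo}. So the local Hurewicz theorem \cite{Hu} shows that $\Sigma$ is locally $j$-connected for all $j$, and it is an ANR homology manifold (compare \cite[\S5]{Q2}). It is connected and has a manifold point, so it has a resolution \cite{Q1}. By Edwards's theorem \cite{Ed} it is a manifold. The topological Poincar\'e conjecture \cite{Ne} finishes the proof.
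\end{proof}

\section{Proof of Theorem \ref{main}}

Joining an involution of a sphere with the free involution of $S^0$ does not change its fixed set. So it is enough to construct an involution of $S^N$, where $N$ is determined by
\[
2e+10\le N\le 2e+13,\qquad c:=N-r\equiv3\pmod4.
\]
Put $m=\lfloor N/2\rfloor$, $k=m+2$ and $\ell=N+1$. Since $r<a$, we have
\begin{equation}\label{range}
a+4\le m,\qquad N-m<k,\qquad k+1<N-a,\qquad k+2<c.
\end{equation}
The model is the linear case, where the free part of $S^N$ is $\R^{r+1}\times S^{c-1}$. There are six steps.

\medskip
\noindent{\bf Step I: A bordism class.}
Let $\lambda$ be the canonical line bundle over $\RP^\infty$. Let $\Omega$ be the bordism theory of smooth manifolds $M$ with a map $u:M\to\RP^\infty$ and a stable isomorphism of $TM$ with $u^*(c\lambda)$. An example is $\RP^{c-1}$. Since $c$ is odd, $u$ classifies the orientation cover. The integral homology of the Thom spectrum is the twisted homology of $\RP^\infty$, which is $\Z/2$ or $0$ in every degree. Hence all coefficient groups of $\Omega$ are finite 2-groups.

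By Ingredient \ref{theories}, there are compatible classes $v_i\in\wt\Omega_{N-1}(X_i)$ whose image in $\wt\Omega_{N-1}(Y)$ is represented by $S^r\times\RP^{c-1}\to S^r\subset Y$. Represent $v_i$ by a closed manifold $M_i\to X_i$, with $M_0$ empty. Choose a bordism in $X_i$ from $M_i$ to $M_{i+1}$, and map it to $X_i\times[2^{-i-1},2^{-i}]$ using a height function. The union of these bordisms is an $N$-manifold $V$ without boundary, with a proper map
\[
f=(\pi,u):V\longrightarrow B:=T\times\RP^\ell .
\]

Let $CY=Y\times[0,1]/Y\times\{1\}$, and let $OY$ be the complement of $Y\times\{0\}$. The formula $(y,t)\mapsto[\rho(y),\min(1,2^{i_0}t)]$ defines $\bar\rho:\ol T\to CY$, which sends $T$ properly to $OY$. Taking the inverse image of a level identifies the locally finite bordism group $\Omega_N^{lf}(OY)$ with $\wt\Omega_{N-1}(Y)$. Therefore
\begin{equation}\label{bordant}
V\text{ is properly $\Omega$-bordant over }OY\text{ to }\R^{r+1}\times\RP^{c-1},
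\end{equation}
where $\R^{r+1}$ is the open cone on $S^r\subset Y$. In particular the mod 2 class $f_*[V]$ is nonzero. The group $H^{lf}_N(B;\Z/2)$ has order two, so
\begin{equation}\label{class}
f_*[V]=[T]\times[\RP^{c-1}].
\end{equation}

\medskip
\noindent{\bf Step II: Surgery below the middle dimension.}
We arrange that the orientation cover $\wt V$ is $(m-1)$-connected over $X$. Adding a bounding $N$-sphere at each vertex of $T$ makes it $(-1)$-connected over $X$. Suppose it is $(j-1)$-connected over $X$, with $0\le j<m$.

Project the spheres of Ingredient \ref{kill}(1) to $V$. They bound a null family of discs in $B$, because they lift to $T\times S^\ell$. As $2j<N$ and the stable normal bundle comes from $B$, we can do surgery on disjoint small framed representatives, preserving the $\Omega$-structure \cite[Ch.~1]{Wa}. The double cover of the trace is $j$-connected over $X$. It is obtained from the new $\wt V$ by attaching a null family of cells of dimension $N-j\ge j+2$. So the new $\wt V$ is also $j$-connected over $X$. These surgeries preserve \eqref{bordant} and \eqref{class}.

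\medskip
\noindent{\bf Step III: The remaining homology is projective.}
Apply Ingredient \ref{kill}(1) twice more, attaching free orbits of cells of dimensions $m+1$ and $k$. This gives a free $G$-complex $K\supset\wt V$ which is $(k-1)$-connected over $X$. We claim that
\[
P=\bH_k(K)
\]
is a finitely generated projective $\cB(R)$-module.

First forget the action. Put $A=C(T)$ and $A^\vee=A^{N-*}$. These complexes are concentrated in degrees $[0,a]$ and $[N-a,N]$, respectively. Let $\Delta$ be the Poincar\'e duality equivalence of $\wt V$. It is controlled, as one sees from dual cells. Define
\[
\iota=\Delta\pi^*:A^\vee\longrightarrow C(\wt V).
\]
By Ingredient \ref{kill}(2), $\pi$ and its section $s$ give a splitting $C(\wt V)\simeq A\oplus C'$, where $C'$ lives in degrees $\ge m$. Hence $\cone(\iota)\simeq (C')^{N-*}$ lives in degrees $\le N-m$. The cone of
\[
(s,\iota):A\oplus A^\vee\longrightarrow C(K)
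\]
is built from $\cone(\iota)$, the suspension of $A$, and the added cells. So it lives in degrees $\le k$. It is exact below degree $k$, by Ingredient \ref{kill}(2). Its only homology is therefore in degree $k$, and by \eqref{range} this is $P$. Thus $P$ is finitely generated projective over $\cB(\Z)$. We also obtain $\bH_{k+1}(K)=0$.

Now work in $\cB(\Z/2)$, with the chain complexes of the orbit spaces. Consider
\[
C(B)^{N-*}\xrightarrow{\ f^*\ }C(V)^{N-*}\simeq C(V)\xrightarrow{\ f_*\ }C(B).
\]
By \eqref{class}, the composite $\theta$ is controlled chain homotopic to the tensor product of the cap products with $[T]$ and $[\RP^{c-1}]$. The first factor is an equivalence, by Ingredient \ref{duality}. The second is a map of complexes with zero differential. It is bijective in degrees $0,\dots,c-1$, with kernel in negative degrees and cokernel in degrees $\ge c$. Consequently $\cone(\theta)$ lives in degrees $\le a$ and $\ge c$.

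The cone $\Gamma_0$ of $C(\wt V)\to C(T\times S^\ell)$ is a complex in $\cB(R)$ which is exact in degrees $\le m$. So $\cone(f_*)=\Gamma_0\otimes_R\Z/2$ lives in degrees $\ge m+1$. Dually, $\cone(f^*)$ lives in degrees $\le N-m$.

Let $J$ be a $\cB(R)$-module which is annihilated by 2 and has trivial $G$-action. The exact triangle
\[
\cone(f^*)\to\cone(\theta)\to\cone(f_*)
\]
and \eqref{range} give $H^{k+2}(\Hom(\Gamma_0,J))=0$.

Extend $\wt V\to T\times S^\ell$ equivariantly over $K$, and let $\Gamma$ be the cone of $C(K)\to C(T\times S^\ell)$. The quotient $\Gamma/\Gamma_0$ is concentrated in degrees $\le k+1$. So $H^{k+2}(\Hom(\Gamma,J))=0$ as well. On the other hand, $\Gamma$ is exact in degrees $\le k$ and in degree $k+2$, and $\bH_{k+1}(\Gamma)=P$. After a contractible summand is removed, it is the beginning of a projective resolution of $P$. We conclude that
\begin{equation}\label{ext}
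\Ext^1_{\cB(R)}(P,J)=0.
\end{equation}

The same holds for every $J$ annihilated by 2, since $G$ acts trivially on $(1+g)J$ and on $J/(1+g)J$. Finally, let $I$ be the kernel of the action map $R\otimes P\to P$. The induced module $R\otimes P$ is finitely generated projective over $\cB(R)$. Multiplication by 2 on $P$ factors through it, so 2 annihilates $\Ext^1(P,I)$. As $I$ has no 2-torsion, there is an exact sequence
\[
\Ext^1(P,I)\xrightarrow{\ 2\ }\Ext^1(P,I)\longrightarrow\Ext^1(P,I/2I)=0.
\]
Thus $\Ext^1(P,I)=0$, and $P$ is a summand of $R\otimes P$. This proves the claim.

\medskip
\noindent{\bf Step IV: A Poincar\'e complex.}
By \eqref{K}, we can make $P$ free by wedging a null family of free orbits of $k$-spheres onto $K$. A basis of $P$ is then represented by a null family of cycles, and so, by Ingredient \ref{kill}(3), by a null family of spheres. Attach free orbits of $(k+1)$-cells along these. We obtain a free $G$-complex $\wt E\supset\wt V$, 1-connected over $X$, for which
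\begin{equation}\label{split}
(s,\iota):A\oplus A^\vee\longrightarrow C(\wt E)
\end{equation}
is an isomorphism on $\bH_*$, and hence a chain equivalence in $\cB(\Z)$. Under \eqref{split}, $\pi_*$ is the projection to $A$, because there are no nonzero maps $A^\vee\to A$ for degree reasons.

Let $E=\wt E/G$, let $\varphi:V\to E$ be the inclusion, and put $[E]=\varphi_*[V]$. Cap product with $[E]$ is the map $\Delta_E=\varphi_*\Delta\varphi^*$. Using \eqref{split}, regard it as a map $A^\vee\oplus A\to A\oplus A^\vee$. The components $A^\vee\to A$ and $A\to A^\vee$ vanish for degree reasons. The component $A^\vee\to A^\vee$ is homotopic to the identity, since $\Delta_E\pi^*=\varphi_*\iota$. By the symmetry of cap product, the component $A\to A$ is its dual, up to sign and homotopy.

So $\Delta_E$ is an isomorphism on $\bH_*$. It is a map of bounded free complexes over $\cB(R)$, so it is a chain equivalence in $\cB(R)$. Thus $E$ satisfies the hypotheses of Ingredient \ref{surgery}. The map $u$ extends to $E\to\RP^\ell$, and the stable normal bundle of $V$ is pulled back from $\RP^\ell$. Hence $\varphi$ is a degree one normal map.

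\medskip
\noindent{\bf Step V: Removing the surgery obstruction.}
By \eqref{L}, the obstruction $\sigma(\varphi)$ lies in a group of order two. We show that it can be changed.

Take $\kappa$ from Ingredient \ref{wall}, with $j=c-1$. Let $\psi:V'\to V$ be the proper degree one normal map classified by $\kappa u$. Push its obstruction forward along $\bar\rho$ to
\[
L_N^{-\infty}(\cB(CY,Y;R))=\wt H_{N-1}(Y;\mathbf L^{-\infty}(R)).
\]
The class $\kappa$ also defines a normal map over the bordism in \eqref{bordant}, which maps to $\RP^\ell$ since it has dimension $\ell$. So the image of $\sigma(\psi)$ is the obstruction of the product of $\R^{r+1}$ with the normal map classified by $\kappa|\RP^{c-1}$. By Ingredients \ref{wall} and \ref{steenrod}, this is the image of the generator of
\[
\wt H_{N-1}(S^r;\mathbf L^{-\infty}(R))=L_{c-1}(R)=\Z/2.
\]
In any homology theory, the kernel of the map induced by $S^r\subset Y$ consists of the multiples of 2. Hence $\sigma(\psi)\ne0$.

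The normal invariant of $\psi$ is pulled back from $E$, so $\varphi\psi$ is again a degree one normal map. The composition formula \cite[\S4]{R1} gives $\sigma(\varphi\psi)=\sigma(\varphi)+\sigma(\psi)$. One of $\varphi$ and $\varphi\psi$ therefore has zero obstruction. By Ingredient \ref{surgery}, $E$ is controlled homotopy equivalent to a PL $N$-manifold $W$.

\medskip
\noindent{\bf Step VI: Compactification.}
The double cover $\wt W$ is a free $G$-manifold with an invariant proper map $\pi:\wt W\to T$, and it is 1-connected over $X$. Let
\[
\Sigma=\wt W\sqcup X,
\]
and extend $\pi$ by the identity of $X$ to $\bar\pi:\Sigma\to\ol T$. Give $\Sigma$ the topology generated by the open subsets of $\wt W$ and the sets $\bar\pi^{-1}(O)$, for $O$ open in $\ol T$. It is compact, Hausdorff and second countable. It is finite dimensional by the countable sum theorem. The deck transformation extends, by the identity on $X$, to an involution of $\Sigma$ with fixed set exactly $X$.

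It remains to check the hypotheses of Ingredient \ref{recognition}. Since $\wt W$ is 1-connected over $X$, it is dense, simply connected, and uniformly locally 0- and 1-connected.

Let $O$ run over the neighborhoods in $\ol T$ of a point of $X$. As $\bar\pi$ is the identity over $X$, the two maps
\[
\bar\pi^{-1}(O)\to O,\qquad \pi^{-1}(O\cap T)\to O\cap T
\]
have the same relative cohomology with compact supports. By (T2), that of the first is pro-isomorphic to $\{H^*_c(\bar\pi^{-1}(O);\Z)\}$. By the dual of \eqref{split}, the cone of $\pi^*:A^{N-*}\to C(\wt W)^{N-*}$ is controlled equivalent to $A$. So that of the second is pro-isomorphic to $\{H_{N-*}(O\cap T;\Z)\}$. By (T1), this is $\Z$ in degree $N$ and zero otherwise.

The same calculation with $O=\ol T$ gives $\wt H^*(\Sigma;\Z)\cong H_{N-*}(T;\Z)$, compatibly with the local ones. Thus $\Sigma$ is an orientable integral cohomology $N$-manifold with the cohomology of $S^N$. By Ingredient \ref{recognition} it is homeomorphic to $S^N$, and Theorem \ref{main} follows. \qed

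\section{The case of Euclidean space}

We prove Theorem \ref{quinn}. Coefficients are $\Z/2$. Over a field, a metrizable homology manifold is a cohomology manifold and is cohomologically locally connected \cite[V.16]{Br}. Let $r$ be the cohomological dimension of $X$. If $r=0$, then $X$ is a point and a linear model will do.

Otherwise $X$ is noncompact. We claim that its one point compactification $X^+$ is a Smith $r$-sphere. By Poincar\'e duality, $\wt H^*(X^+)=H_c^*(X)$ is $\Z/2$ in degree $r$ and zero elsewhere. The local condition holds at the points of $X$, so only the point $\infty$ needs attention.

Let $D$ run over the nonempty compact subsets of $X$. By cohomological local connectedness, the restriction to $D$ from a compact neighborhood of $D$ has finite rank \cite[II.17]{Br}. So the inverse system $\{\wt H^*(D)\}$ is Mittag-Leffler. Its limit is $\wt H^*(X)=0$, and hence it is pro-zero. The exact sequences of the pairs $(X^+,D)$ now show that $\{H^*_c(X^+\setminus D)\}$ maps pro-isomorphically to $\wt H^*(X^+)$. This proves the claim.

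Since $X^+\subset S^n\subset\R^{n+1}$, Theorem \ref{main} gives an involution of $S^k$ with fixed set $X^+$, for each $k\ge2n+15$. Remove the point $\infty$. This leaves an involution $\tau$ of $\R^k$ whose fixed set is the image of a closed embedding $\beta:X\to\R^k$. The involution $(-1)\times\tau$ of $\R^n\times\R^k$ has fixed set $\{0\}\times\beta(X)$.

We finish with Klee's trick \cite{Kl}. Extend $\beta$ to a map $b:\R^n\to\R^k$, and extend $\beta^{-1}$ to a map $b':\R^k\to\R^n$. The homeomorphism $(x,y)\mapsto(x+b'(y),y)$ carries $\{0\}\times\beta(X)$ to the graph of $\beta$. The homeomorphism $(x,y)\mapsto(x,y-b(x))$ carries this graph to $X\times\{0\}$. Conjugating by their composite gives the required involution. \qed

\section{The dimension of the fixed set}

We prove Corollary \ref{dimension}. Cohomological dimension never exceeds covering dimension, and Smith $r$-spheres with $r\le2$ are spheres. So the conditions are necessary. Linear involutions give $d=r$.

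Suppose $3\le r\le d$. We use two theorems of Dranishnikov. There is a compactum $Q$ with $\dim Q=d$ and $\dim_{\Z/2}Q=1$, for example a fundamental compactum of type $(\mathbb Q,d)$ \cite[Corollary 5.3]{D3}. Further, any compactum $Q$ with $\dim_{\Z/2}Q\le1$ is the image of a compactum $Z$ with $\dim Z\le1$, under a map with $\Z/2$-acyclic fibers (\cite{D1}, \cite[Theorem 8.7]{D3}).

Embed $Z$ in $S^r$, which is possible since $r\ge3$, and form $X=S^r\cup_ZQ$. By the countable sum theorem, $\dim X=d$. The quotient map $q:S^r\to X$ has $\Z/2$-acyclic fibers. For open $O\subset X$, the Vietoris--Begle theorem and Poincar\'e duality give
\[
H_c^*(O;\Z/2)\cong H_{r-*}(q^{-1}(O);\Z/2).
\]
As $O$ shrinks to a point, the sets $q^{-1}(O)$ shrink to an acyclic continuum, so they have the pro-homology of a point. Hence $X$ is a Smith $r$-sphere. It embeds in $\R^{2d+1}$, so it is the fixed set of an involution of $S^n$ for every $n\ge4d+15$.

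The involution of \S3 reverses orientation, and each join with $S^0$ changes its degree. So the involution of $S^n$ preserves orientation when $n-r$ is even. Taking $r=3$, $d=4$ and $n=31$ gives an orientation preserving involution whose fixed set has covering codimension 27. \qed

\end{document}
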